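\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }

\title{Backscattering and Localization of Edge States\\ in Two-Edge Quantum Hall Strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An electron confined to a strip in a constant magnetic field $B$ has edge states that run in opposite directions along the two walls. We determine what a weak random potential does to these states at energies between two Landau levels. For small disorder strength $\lambda$ and large width $L$, we prove that the spectrum is almost surely pure point and that the localization length is
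\[
\exp\Big(2L\big(\sqrt{B\log(1/\lambda)}+O(1)\big)\Big).
\]
Thus backscattering is exponentially small in $L$, and not Gaussian as the Born approximation suggests. Up to the term $O(1)$, no bounded potential of the same size backscatters more strongly. On the scale of the localization length, transport is universal. As $L\to\infty$ at fixed disorder, the $\nu$ Lyapunov exponents of the edge channels approach the ratios $1:3:\dots:2\nu-1$, and the transmission eigenvalues converge to the DMPK diffusion of the unitary class. We impose a nondegeneracy condition on the disorder, which holds for example for impurities of random position, size and strength.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

The integer quantum Hall effect is measured in bars with two edges. In the explanation given by Halperin \cite{Ha} and B\"uttiker \cite{Bu}, the current flows in channels attached to the edges. All channels on one edge run the same way, so an electron can reverse its direction only by crossing the bar, and this is why the conductance is quantized. In this paper we compute how often a random potential makes the electron cross, and we find the consequences for the spectrum and the conductance.

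Let $\Omega=(0,L)\times\R$, where $L$ is a positive integer, and let $B>0$. We consider
\begin{equation}
H=H_0+\lambda V,\qquad H_0=p_x^2+(p_y-Bx)^2,
\end{equation}
on $L^2(\Omega)$ with Dirichlet boundary conditions. Here $V$ is real, $|V|\le1$ and $\lambda>0$. The Landau levels are $E_n(B)=(2n+1)B$. We fix an integer $\nu\ge1$ and a compact interval
\[
I\subset(E_{\nu-1}(B),E_\nu(B)).
\]
At an energy $E\in I$, each edge of a wide strip carries $\nu$ channels.

If there is only one edge, weak disorder leaves absolutely continuous spectrum between the Landau levels \cite{MMP,DBP,FGW}. Becker and Yang \cite{BY} recently found absolutely continuous edge spectrum even in a mobility gap. With two edges, absolute continuity is known to survive perturbations that are periodic or decay along the strip \cite{EJK,HS,BRS}. For perturbations that are merely bounded, Combes, Hislop and Soccorsi \cite{CHS} showed that edge currents persist for a long time, and Hislop and Soccorsi \cite{HS} bounded these currents from below. Ferrari and Macris \cite{FM} constructed current-carrying eigenstates on a finite cylinder. The spectral type of the infinite strip with a random potential was left open in \cite[Section 3]{HS}. The classical localization theorems for lattice strips \cite{KS,KLS} do not settle it, since they rely on independent finite-dimensional transfer matrices. They also say nothing about the dependence on the width.

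\subsection{Main Results}

All of our results involve the rate
\begin{equation}
\kappa_0=\sqrt{B\log(1/\lambda)}.
\end{equation}
If $V$ has bounded support, the amplitudes of the $2\nu$ edge channels on the two sides of the sample are related by a transfer matrix in $U(\nu,\nu)$, constructed in section \ref{sub-pert}. Write its singular values as $e^{\pm t_j}$, with $0\le t_1\le\dots\le t_\nu$. The transmission eigenvalues are $\cosh^{-2}t_j$, and the Landauer conductance in units of $e^2/h$ is
\[
\mathcal G=\sum_{j=1}^\nu\cosh^{-2}t_j .
\]
Our first result holds for every potential. Here and below, $C$ and $\lambda_0$ do not depend on $\lambda$, $L$ or $E\in I$.

\begin{theorem}\label{thm-det}
There are $C$ and $\lambda_0>0$ such that the following holds for $\lambda<\lambda_0$, $L\ge L_0(\lambda)$ and $E\in I$. If $|V|\le1$ and $V$ vanishes outside $0\le y\le N$, where $N\ge1$ is an integer, then
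\[
0\le\nu-\mathcal G\le N^2e^{-2(\kappa_0-C)L}.
\]
\end{theorem}

The main point of the paper is that random potentials attain this rate. Let $r\ge1$ be an integer, let $Q=[0,1]^2$ and $Q_r=[-r,r]^2$, and let $v$ be a real random function with
\begin{equation}\label{vbound}
\operatorname{supp}v\subset Q_r,\qquad\|v\|_\infty\le(2r+1)^{-2}.
\end{equation}
We take for $V$ the restriction to $\Omega$ of $\sum_{m\in\Z^2}v_m$, where the functions $v_m(\cdot+m)$ are independent copies of $v$. We use two hypotheses.

\begin{itemize}
\item[(H1)] There are $C,p>0$ such that, for all $h\in H^1(Q_r)$ and $0<\delta\le1$,
\[
\|h\|_{L^2(Q)}^2\le\delta^2\|h\|_{H^1(Q_r)}^2+C\delta^{-p}\,\Var\!\int vh .
\]
\item[(H2)] We have $v=qu+\tilde v$. Here $q$ is a real random variable with a density, independent of the pair $(u,\tilde v)$, and $u$ is bounded, nonnegative, supported in $Q_r$ and almost surely positive on some open disc.
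\end{itemize}

Hypothesis (H1) says that the disorder has fluctuations on all short scales, with at least polynomial strength. Both hypotheses hold for impurities of any continuous nonnegative profile whose position, size and strength are random. They also hold for the Anderson potential $\sum q_m1_{m+Q}$ after an arbitrarily small random admixture of higher harmonics. See section \ref{sub-ex}.

Let $t_j(N)$ belong to the finite sample made of the $v_m$ with $0\le m_2<N$. The Lyapunov exponents
\[
\gamma_j=\gamma_j(E,\lambda,L)=\lim_{N\to\infty}t_j(N)/N,\qquad j=1,\dots,\nu,
\]
exist almost surely and are not random. The {\it localization length} is $\xi=1/\gamma_1$.

\begin{theorem}\label{thm-length}
Assume {\rm(H1)}. There are $C$ and $\lambda_0>0$ such that, for $\lambda<\lambda_0$, $L\ge L_0(\lambda)$ and $E\in I$,
\begin{equation}\label{xi}
e^{2(\kappa_0-C)L}\le\xi\le e^{2(\kappa_0+C)L}.
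\end{equation}
Moreover, $\gamma_j/\gamma_1\to2j-1$ as $L\to\infty$ at fixed $\lambda$, uniformly in $E\in I$.
\end{theorem}

\begin{theorem}\label{thm-pp}
Assume {\rm(H1)} and {\rm(H2)}, and let $\lambda<\lambda_0$ and $L\ge L_0(\lambda)$. The following statements hold almost surely.
\begin{enumerate}
\item The spectrum of $H$ in $I$ is pure point.
\item Every eigenfunction $\psi$ with eigenvalue $E\in I$ satisfies
\[
-\gamma_\nu(E)\le\limsup_{n\to\pm\infty}\frac1{|n|}\log\|\psi\|_{L^2(|y-n|<1)}\le-\gamma_1(E).
\]
\item Let $V_y=p_y-Bx$. For every $\psi$ in the range of the spectral projection $E_H(I)$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\langle e^{-itH}\psi,V_ye^{-itH}\psi\rangle\,dt=0 .
\]
\end{enumerate}
\end{theorem}

The last statement shows that the edge currents of a disordered strip are transient. Note also that $I\subset\sigma(H)$ almost surely, by the usual Weyl sequences, whenever $\|v\|_\infty$ takes arbitrarily small values with positive probability.

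\begin{theorem}\label{thm-dmpk}
Assume {\rm(H1)}, and fix $\lambda<\lambda_0$ and $E\in I$. Let $L\to\infty$ and $N/\xi\to s\in[0,\infty)$. Then $(t_1(N),\dots,t_\nu(N))$ converges in law to the position at time $s$ of the diffusion that starts at the origin and has generator
\begin{equation}\label{dmpk}
\frac1{2\mathcal J}\sum_{j=1}^\nu\frac{\partial}{\partial t_j}\,\mathcal J\frac{\partial}{\partial t_j},
\qquad
\mathcal J=\prod_j\sinh2t_j\prod_{i<j}\big(\sinh^2t_i-\sinh^2t_j\big)^2 .
\end{equation}
In particular, the limiting law of $\mathcal G$ depends only on $\nu$ and $s$.
\end{theorem}

The operator \eqref{dmpk} defines the equation of Dorokhov, Mello, Pereyra and Kumar (DMPK) for the unitary class \cite{Do,MPK,Be}. It is the radial part of a Brownian motion on a symmetric space \cite{Hu}, and this fixes the meaning of starting at the origin. The equation is usually derived by assuming that scattering is isotropic among the channels. The microscopic derivations in \cite{BDR,BBDR} let the disorder tend to zero, and \cite{RSB} discusses a weaker random phase property. Here the disorder is fixed and isotropy is proved. It holds because the channels on one edge mix on a length that is negligible compared with $\xi$.

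The value of $\kappa_0$ has a simple heuristic explanation. The unperturbed edge states have Gaussian tails, so a single collision turns the electron back with amplitude about $\lambda e^{-BL^2/4}$. But the electron can also cross by a chain of collisions at spacing $a$. Each link has amplitude about $\lambda e^{-Ba^2/4}$, and
\begin{equation}\label{opt}
\min_{a>0}\frac{\log(1/\lambda)+Ba^2/4}{a}=\kappa_0,\qquad\mbox{attained at }a=\frac{2\kappa_0}{B}.
\end{equation}
This mechanism is due to Shklovskii \cite{Sh} and was developed by Li and Thouless \cite{LT} and by Raikh and Shahbazyan \cite{RS}. That smooth potentials can destroy the Gaussian decay of magnetic eigenfunctions was proved by Erd\H os \cite{Er}.

The difficulty in making \eqref{opt} rigorous is the lower bound, since the chains interfere and their length grows with $L$. We do not sum them. We apply a maximum principle to the mean intensity of a wave that starts on the left edge. If this intensity fell off faster than \eqref{opt} allows, resampling a single impurity would produce a fluctuation further to the right that exceeds the intensity there.

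The results have some limits. We treat weak disorder, hard walls and wide strips, and we do not prove that $L^{-1}\log\xi$ converges. An alloy potential with a single fixed profile does not satisfy (H1), so among the theorems above only Theorem \ref{thm-det} applies to it.

\subsection{Contents}

In section \ref{sec-tm} we reduce the Schr\"odinger equation on the strip exactly to a product of $2\nu\times2\nu$ matrices, and we prove Theorem \ref{thm-det}. Section \ref{sec-low} contains the lower bound on backscattering. In section \ref{sec-avg} we average the matrix product and prove Theorems \ref{thm-length} and \ref{thm-dmpk}. Theorem \ref{thm-pp} is proved in section \ref{sec-spec}. The facts we need about the dispersion curves are in Appendix 1, section \ref{sec-app1}. Appendix 2, section \ref{sec-app2}, contains a resolvent estimate and the verification of the examples.

Constants $C,c>0$ depend only on $B$, $I$ and the law of $v$, while $C_\lambda,c_\lambda>0$ may also depend on $\lambda$. We always take $\lambda$ small first and then $L$ large. All estimates are uniform in $E\in I$.

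\section{Transfer Matrices for Two-Edge Geometries}\label{sec-tm}

\subsection{Basic Analysis of the Unperturbed Strip}

The Fourier transform in $y$ decomposes $H_0$ into the Dirichlet operators
\[
h_0(k)=p_x^2+(k-Bx)^2\quad\mbox{on }L^2(0,L).
\]
Their eigenvalues are $\omega_1(k)<\omega_2(k)<\cdots$, with real normalized eigenfunctions $\varphi_j(x;k)$. By Lemma \ref{lm-disp}, the equation $\omega_j(k)=E$ has two roots $k_j^\pm$ for each $j\le\nu$, and none for $j>\nu$. The sign $-$ refers to the left edge, the sign $+$ to the right edge, and $\pm\omega_j'(k_j^\pm)>0$. Let $e_j^\pm$ be the standard basis of $\C^{2\nu}=\C^\nu_-\oplus\C^\nu_+$, and define
\begin{equation}
\Phi e_j^\pm=|\omega_j'(k_j^\pm)|^{-1/2}\varphi_j(x;k_j^\pm)e^{ik_j^\pm y},\qquad Je_j^\pm=\pm e_j^\pm .
\end{equation}
We write $\Phi^*f$ for the vector with components $\langle\Phi e_j^\pm,f\rangle$. Subscripts $\pm$ on vectors and matrices denote blocks.

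Let $\alpha>0$ be the constant of Lemma \ref{lm-fiber}, and put $X_\pm=e^{\pm\alpha y}L^2(\Omega)$. Elements of $X_+$ decay as $y\to-\infty$, and elements of $X_-$ decay as $y\to+\infty$. All equations are understood weakly, for functions that are $H^1$ on bounded sets and vanish on $\partial\Omega$.

\begin{lemma}\label{lm-free}
For $f\in X_\pm$, the equation $(H_0-E)\psi=f$ has a unique solution $\psi=R_\pm f$ in $X_\pm$. For all real $\kappa$,
\begin{equation}\label{weighted}
\|e^{\kappa x}R_\pm e^{-\kappa x}\|_{X_\pm\to X_\pm}\le\Theta(|\kappa|),\qquad\Theta(\kappa)\equiv C_0e^{\kappa^2/B+C_0\kappa}.
\end{equation}
For $f\in X_+\cap X_-$,
\begin{equation}\label{jump}
R_+f-R_-f=i\Phi J\Phi^*f .
\end{equation}
The same statements hold with $\alpha/2$ in place of $\alpha$, and the two versions of $R_\pm$ agree on their common domain.
\end{lemma}

\begin{proof}
On $X_\pm$ the Fourier transform lives on the line $\operatorname{Im}k=\mp\alpha$, where $H_0-E$ acts as $h_0(k)-E$. The first two claims therefore follow from Lemma \ref{lm-fiber} and Plancherel's theorem. By the same lemma, the only poles of $(h_0(k)-E)^{-1}$ in $|\operatorname{Im}k|\le\alpha$ are the $k_j^\pm$. The residue at $k_j^\pm$ is the projection on $\varphi_j$ divided by $\omega_j'(k_j^\pm)$. Shifting the contour gives \eqref{jump} and the last claim.
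\end{proof}

Set $\kappa_-=\kappa_0-C_1$. Since $e^{\kappa_0^2/B}=1/\lambda$, we can fix $C_1$ so that $\lambda\Theta(\kappa_-)\le1/2$ for all small $\lambda$. For real $W$ with $|W|\le1$, the operator $H_0+\lambda W-E$ then has the inverse $R_\pm(W)=(1+\lambda R_\pm W)^{-1}R_\pm$ on $X_\pm$, and
\begin{equation}\label{weightedW}
\|e^{\kappa x}R_\pm(W)e^{-\kappa x}\|_{X_\pm\to X_\pm}\le2\Theta(|\kappa|),\qquad|\kappa|\le\kappa_- .
\end{equation}
These norms do not change if the weights $e^{\pm\alpha y}$ are translated.

\subsection{Perturbation of the Edge Modes}\label{sub-pert}

By a {\it solution for $W$} we mean a function $\psi\in X_++X_-=e^{\alpha|y|}L^2(\Omega)$ with $(H_0+\lambda W-E)\psi=0$. If $W$ vanishes for large positive $y$, the columns of
\[
\Phi_W\equiv\Phi-\lambda R_-(W)W\Phi
\]
are the unique solutions for $W$ that differ from the columns of $\Phi$ by elements of $X_-$.

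\begin{lemma}\label{lm-alg}
Let $W,W'$ be bounded by $1$ and vanish for large positive $y$, and let $W'-W$ have bounded support.
\begin{enumerate}
\item Every solution for $W$ is $\Phi_W\beta$ for a unique $\beta\in\C^{2\nu}$.
\item The matrix
\begin{equation}\label{Kdef}
K(W',W)=1-i\lambda J\Phi_{W'}^*(W'-W)\Phi_W
\end{equation}
is the unique matrix $K$ for which the columns of $\Phi_{W'}K-\Phi_W$ lie in $X_+$. It satisfies $K^*JK=J$, and $K(W'',W')K(W',W)=K(W'',W)$ for a third such potential $W''$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first extend \eqref{jump}. Let $f\in X_+\cap X_-$, $\psi=R_+(W)f$ and $f_1=f-\lambda W\psi$. Then $f_1\in X_+\cap X_-$, so $\psi=R_-f_1+i\Phi J\Phi^*f_1$. Hence $\psi-i\Phi_WJ\Phi^*f_1$ lies in $X_-$, and it must equal $R_-(W)f$. The operators $R_\pm(W)$ are adjoint for the pairing of $X_+$ with $X_-$, so $\Phi^*f_1=\Phi_W^*f$. Thus
\begin{equation}\label{jumpW}
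R_+(W)f-R_-(W)f=i\Phi_WJ\Phi_W^*f .
\end{equation}

Now let $\psi$ be a solution for $W$. Choose a smooth $\theta(y)$ equal to $0$ for $y<0$ and to $1$ for $y>1$, and put $f=[H_0,\theta]\psi$. Then $\theta\psi=R_+(W)f$ and $(\theta-1)\psi=R_-(W)f$, so $\psi=\Phi_W\beta$ by \eqref{jumpW}. If $\Phi_W\beta\in X_+$, then $\Phi_W\beta=0$. This forces $\Phi\beta\in X_-$ and so $\beta=0$. We have proved (1) and the uniqueness in (2).

We have $\Phi_{W'}=\Phi_W-\lambda R_-(W')(W'-W)\Phi_W$. By \eqref{jumpW},
\[
\Phi_W-\lambda R_+(W')(W'-W)\Phi_W=\Phi_{W'}K(W',W),
\]
so $K(W',W)$ has the stated property. The product rule follows from uniqueness. Finally, \eqref{Kdef} gives $JK(W',W)^*J=K(W,W')=K(W',W)^{-1}$.
\end{proof}

If $V$ has bounded support, the solution that behaves like $\Phi\beta$ at $y=-\infty$ behaves like $\Phi K(V,0)\beta$ at $y=+\infty$. Thus $K(V,0)\in U(\nu,\nu)$ is the transfer matrix of the introduction.

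A {\it configuration} is a family $(v_m)$ of real functions with $\operatorname{supp}v_m\subset m+Q_r$ and $\sum|v_m|\le1$. We identify it with its sum $V$. Row $n$ consists of the sites $m$ with $m_2=n$. Let $W_n$ be the sum over the rows below $n$, and define
\[
K_n=K(W_{n+1},W_n),\qquad K_{[n,n')}=K_{n'-1}\cdots K_n=K(W_{n'},W_n),
\]
\[
\Psi_n=\Psi_n(V)=\Phi_{W_n}-\lambda R_+(V)(V-W_n)\Phi_{W_n}.
\]
The matrix $K_n$ depends only on the rows up to $n$.

\begin{lemma}\label{lm-psi}
Every solution for $V$ has the form $\psi=\Psi_n\beta_n$, with $\beta_{n+1}=K_n\beta_n$. We have
\begin{equation}\label{close}
\|e^{-\alpha|y-n|}(\Psi_n-\Phi)\|\le C\lambda,\qquad c|\beta_n|\le\|e^{-\alpha|y-n|}\psi\|\le C|\beta_n|,
\end{equation}
\begin{equation}\label{tails}
\|e^{\kappa_-x}e^{-\alpha|y-n|}\Psi_ne_j^-\|+\|e^{\kappa_-(L-x)}e^{-\alpha|y-n|}\Psi_ne_j^+\|\le C_\lambda .
\end{equation}
If $V$ and $V'$ differ only in row $n$ and have no rows with index $\ge n'$, where $n'>n$, then
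\begin{equation}\label{resample}
K'_{[n,n')}-K_{[n,n')}=-i\lambda K'_{[n,n')}J\,\Psi_n(V')^*(V'-V)\Psi_n(V).
\end{equation}
\end{lemma}

\begin{proof}
The columns of $\Psi_n$ are the unique solutions for $V$ that differ from those of $\Phi_{W_n}$ by elements of $X_+$. Lemma \ref{lm-alg} therefore gives $\Psi_{n+1}K_n=\Psi_n$. If $\psi$ is a solution for $V$, then $\psi+\lambda R_+(W_n)(V-W_n)\psi$ is a solution for $W_n$. It equals some $\Phi_{W_n}\beta_n$, and then $\psi=\Psi_n\beta_n$.

Since $W_n$ vanishes for $y>n+r$, we have $\|e^{\alpha(y-n)}W_n\Phi\|\le C$. By \eqref{weightedW}, $\|e^{\alpha(y-n)}(\Phi_{W_n}-\Phi)\|\le C\lambda$. Since $V-W_n$ vanishes for $y<n-r$, we get in the same way $\|e^{-\alpha(y-n)}(\Psi_n-\Phi_{W_n})\|\le C\lambda$. This is the first part of \eqref{close}. The second part follows because $\|e^{-\alpha|y-n|}\Phi\beta\|$ is comparable to $|\beta|$, uniformly in $L$, by Lemma \ref{lm-disp}. The same argument with the weights $e^{\kappa_-x}$ and $e^{\kappa_-(L-x)}$ gives \eqref{tails}, starting from \eqref{modetail}.

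In the situation of \eqref{resample}, write $K=K_{[n,n')}$. Then $\Psi_n(V)=\Phi_VK$, $\Psi_n(V')=\Phi_{V'}K'$ and $K'=K(V',V)K$. Since $K'J(K')^*=J$, we have $J\Phi_{V'}^*=K'J\Psi_n(V')^*$. Now \eqref{resample} follows from \eqref{Kdef}.
\end{proof}

\subsection{Upper Bound on the Backscattering}

Every $K\in U(\nu,\nu)$ has a polar decomposition
\begin{equation}\label{polar}
K=Ue^Y,\qquad U\in\mathcal K\equiv U(\nu)\times U(\nu),\qquad Y=\begin{pmatrix}0&Z^*\\Z&0\end{pmatrix}.
\end{equation}
We have $\|K^{\pm1}\|=e^{\|Y\|}$ and $\|K_{+-}\|=\|K_{-+}\|=\sinh\|Y\|$. The singular values of $K_{++}$ and $K_{--}$ are at least $1$.

\begin{lemma}\label{lm-cocycle}
There is a number $\eps=C_\lambda e^{-\kappa_-L}$ such that the following holds for all configurations.
\begin{enumerate}
\item $\|K_{[n,n')}\|\le e^{(n'-n)\eps}$.
\item If two configurations agree in the rows $n-d,\dots,n$, then $\|K_n'-K_n\|\le Ce^{-\alpha d/2}$.
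\item If two configurations agree in all rows $n\ge0$, then $\|K_{[0,N)}^{-1}K'_{[0,N)}\|\le1+o(1)$ as $L\to\infty$, uniformly in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Phi_{W_n}=\Psi_n(W_n)$, formula \eqref{Kdef} and the bound \eqref{tails} give $\|(K_n)_{+-}\|\le\eps$. Hence $\|K_n\|\le e^\eps$.

(2) We have $\Phi_{W_n'}-\Phi_{W_n}=-\lambda R_-(W_n')(W_n'-W_n)\Phi_{W_n}$, and $W_n'-W_n$ vanishes for $y>n-d+r$. Therefore
\[
\|e^{\alpha(y-n)}(\Phi_{W_n'}-\Phi_{W_n})\|\le Ce^{-\alpha d/2}\|e^{-\alpha|y-n|/2}\Phi_{W_n}\|\le Ce^{-\alpha d/2},
\]
where we used \eqref{close} with $\alpha/2$. The same holds for $W_{n+1}$, and we insert these bounds in \eqref{Kdef}.

(3) Let $S_N=K_{[0,N)}^{-1}K'_{[0,N)}$. Then $\|S_N\|\le e^{2N\eps}$ and $\|S_{N+1}-S_N\|\le Ce^{(2N+1)\eps-\alpha N/2}$. Use the first bound for $N\le L$ and the second afterwards.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-det}]
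Take for $v_m$ the restriction of $V$ to the cell $m+Q$. Then $K(V,0)=K_{[0,N)}$, so $t_j\le N\eps$ and $\nu-\mathcal G=\sum\tanh^2t_j\le\nu N^2\eps^2$. The theorem follows with $C=C_1+1$.
\end{proof}

Let $D=\operatorname{diag}(e^{ik_j^\pm})\in\mathcal K$. Translation invariance of $H_0$ shows that $D^nK_nD^{-n}$ is the matrix $K_0$ of the configuration translated by $n$ rows. For the random potential, $D^NK_{[0,N)}$ is therefore a stationary ergodic matrix product. By the Furstenberg--Kesten theorem it has nonrandom Lyapunov exponents, and they come in pairs of opposite sign. Deleting the negative rows turns $K_{[0,N)}$ into the transfer matrix of the finite sample. By Lemma \ref{lm-cocycle}(3), this changes the logarithms of the singular values by $o(1)$, uniformly in $N$. Hence the exponents are $\pm\gamma_j$, and it suffices to prove Theorems \ref{thm-length} and \ref{thm-dmpk} for $K_{[0,N)}$.

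\section{Lower Bound on the Backscattering}\label{sec-low}

From now on we assume (H1), and we set $w=2L^2$. The following proposition is the main estimate of the paper.

\begin{proposition}\label{prop-low}
There is a constant $C_2$ such that the following holds with $\kappa_+=\kappa_0+C_2$. Freeze the $v_m$ with $|m_2|>w/2$ at arbitrary values obeying the bounds \eqref{vbound}, and let the others be random. Fix $\beta\in\C^{2\nu}$ with $|\beta_-|=1$ and $|\beta_+|\le1$, and put $K=K_{[-w,w)}$. Then there is a site $m$ with $|m_2|\le w/2$ such that the matrix $K'$, obtained by replacing $v_m$ with an independent copy $v_m'$, satisfies
\begin{equation}\label{low}
\E|(K'\beta-K\beta)_+|^2\ge c_\lambda e^{-2\kappa_+L},\qquad\|K'_{--}-K_{--}\|\le C_\lambda w\eps .
\end{equation}
\end{proposition}

\begin{proof}
The rows with index $\ge w$ play no role, and we delete them. Let $\psi=\Psi_{-w}(V)\beta$. As in \eqref{opt}, put $a=2\kappa_0/B$ and $\Lambda=\log(1/\lambda)$, so that
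\begin{equation}\label{scales}
Ba^2/4=\Lambda,\qquad\kappa_0a=2\Lambda .
\end{equation}
In particular, every positive power of $\lambda$ is much smaller than $e^{-Ca}$. An integer $\rho\ge2r$ and the constant $C_2$ will be fixed in Step 3. We take $\lambda$ so small that $\rho+1\le a$ and $\kappa_+\le3\kappa_0$. The constants $C$, $C_3$, $C_4$ below are then independent of $\rho$ and $C_2$.

\step{Step 1: Choice of the Site}
For $0\le m_1<L$, let $\mu(m)=\E\|\psi\|_{L^2(m+Q)}^2$. We have $\psi=\Psi_n\beta_n$ with $|\beta_n|\le|\beta|e^{\eps|n+w|}$. Hence \eqref{close} gives
\begin{equation}\label{muup}
\mu(m)\le Ce^{|m_2|}.
\end{equation}
Also $|\beta_0|\le2$ and $|(\beta_0)_-|\ge1/2$. On the fixed cell $(\rho+2,0)+Q$, the right-edge modes tend to zero as $L\to\infty$, while the left-edge modes converge to linearly independent functions. By \eqref{close}, for small $\lambda$,
\begin{equation}\label{mulow}
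\mu((\rho+2,0))\ge c(\rho)>0 .
\end{equation}

Let $F$ be the continuous function with $F(0)=0$ whose slope is $\kappa_+$ on $[0,L-3a]$ and $3\kappa_0$ on $[L-3a,L]$. We choose the site $m$ that maximizes
\[
\mu(m)\,e^{2F(m_1)-2|m_2|},
\]
and we write $\mu_*=\mu(m)$. Comparing \eqref{muup} with \eqref{mulow} shows that the maximum exists and that
\begin{equation}\label{where}
m_1\ge\rho+2,\qquad|m_2|\le2F(L)+C_\lambda\le w/2,\qquad\mu_*\ge c_\lambda e^{-2\kappa_+L}.
\end{equation}
For the first inequality we used that $e^{2\kappa_+}c(\rho)$ is large when $\lambda$ is small. By maximality,
\begin{equation}\label{max}
\mu(m')\le\mu_*\,e^{-2(F(m_1')-F(m_1))+2|m_2'-m_2|}\quad\mbox{for all cells }m'.
\end{equation}
Let $Q_*=(m+Q_r)\cap\Omega$ and $\nabla_A=(\partial_x,\partial_y-iBx)$. By \eqref{max} and Caccioppoli's inequality, which holds up to a Dirichlet boundary,
\begin{equation}\label{doubling}
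\E\|\psi\|_{L^2(Q_*)}^2+\E\|\nabla_A\psi\|_{L^2(Q_*)}^2\le e^{Ca}\mu_* .
\end{equation}

Let $V'$ and $\psi'$ be obtained by resampling $v_m$, and put $v_*=v_m'-v_m$. The difference $\phi=\psi'-\psi$ lies in $X_+$, and so
\begin{equation}\label{response}
\phi=-\lambda R_+(V')v_*\psi .
\end{equation}

\step{Step 2: Variance Estimate}
Let $T$ be a nonrandom $C^1$ function and $\tau>0$ a number such that
\begin{equation}\label{Thyp}
|T|+|\nabla_AT|\le\tau e^{Ca}\ \mbox{ on }Q_*,\qquad|T|\ge\tau e^{-Ca}\min(1,L-x)\ \mbox{ on }m+Q .
\end{equation}
We claim that
\begin{equation}\label{variance}
\big(\E|\langle T,v_*\psi\rangle|^2\big)^{1/2}\ge\tau e^{-C_3a}\sqrt{\mu_*}.
\end{equation}

Let $h=\overline T\psi$, extended by zero outside $\Omega$. Since $\nabla h=\overline{\nabla_AT}\,\psi+\overline T\,\nabla_A\psi$, the bound \eqref{doubling} gives $\E\|h\|^2_{H^1(m+Q_r)}\le\tau^2e^{Ca}\mu_*$. By Poincar\'e's inequality and \eqref{doubling}, the part of $m+Q$ within distance $e^{-C'a}$ of the right wall contributes at most $\mu_*/2$ to $\mu_*$, if $C'$ is large. Hence $\E\|h\|^2_{L^2(m+Q)}\ge\tau^2e^{-Ca}\mu_*$.

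For a nonrandom function $f$, put $S(f)=(\Var\int v_mf)^{1/2}$. This is a seminorm, bounded by $\|f\|_{L^1(Q_*)}$. Applying (H1) with $\delta=e^{-C''a}$ and $C''$ large, we obtain
\begin{equation}\label{Sh}
\E\,S(\overline T\psi)^2\ge\tau^2e^{-Ca}\mu_* .
\end{equation}
Let $\psi^\circ$ be obtained by deleting $v_m$. It is independent of $v_m$ and $v_m'$, so
\[
\E|\langle T,v_*\psi^\circ\rangle|^2=2\,\E\,S(\overline T\psi^\circ)^2 .
\]
As in \eqref{response}, $\|\psi-\psi^\circ\|_{L^2(Q_*)}\le C\lambda\|\psi\|_{L^2(Q_*)}$. Replacing $\psi^\circ$ by $\psi$ therefore changes the square root of either side by at most $\lambda\tau e^{Ca}\sqrt{\mu_*}$. This error is negligible compared with \eqref{Sh}, and \eqref{variance} follows.

\step{Step 3: The Site Lies Near the Right Edge}
We show that $L-m_1\le a/2$. Suppose not. Put $b=a$ if $L-m_1>3a$, and $b=a/5$ otherwise. Let $z_0=(x_0,y_0)=m+(b,0)$. By \eqref{where}, the closed disc of radius $b+\rho+1$ about $z_0$ lies in $\Omega$.

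Let $\mathsf U$ denote Kummer's function of the second kind, and write $d=|z-z_0|$. The function
\[
T_0=e^{iB(x+x_0)(y-y_0)/2}\,e^{-Bd^2/4}\,\mathsf U\Big(\frac12-\frac E{2B},1,\frac{Bd^2}2\Big)
\]
solves $(H_0-E)T_0=0$ for $d>0$. As $d\to\infty$, its modulus is asymptotic to a positive constant times $d^{E/B-1}e^{-Bd^2/4}$, and $|\nabla_AT_0|\le Cd\,|T_0|$ \cite[Section 13.7]{DLMF}. Let $T$ be $T_0$ times a smooth radial cutoff that equals $1$ for $2\le d\le b+\rho$ and vanishes for $d\le1$ and $d\ge b+\rho+1$. Then $T$ satisfies \eqref{Thyp} with $\tau=e^{-Bb^2/4}$. Moreover $(H_0-E)T=\eta_0+\eta_1$, where $\eta_0$ is supported in $d\le2$ and $\eta_1$ in $b+\rho\le d\le b+\rho+1$, and
\[
\|\eta_0\|\le C,\qquad\|\eta_1\|\le\tau e^{Ca}e^{-B\rho a/10}.
\]
Pairing the equation $(H_0-E)\phi=-\lambda v_*\psi-\lambda V'\phi$ with $T$ gives
\begin{equation}\label{pair}
-\lambda\langle T,v_*\psi\rangle=\langle\eta_0,\phi\rangle+\langle\eta_1,\phi\rangle+\lambda\langle T,V'\phi\rangle .
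\end{equation}
We estimate the three terms on the right.

For the first term, note that $\psi'$ has the same law as $\psi$. With $\Delta F=F(m_1+b)-F(m_1)$, the bound \eqref{max} gives
\[
\big(\E|\langle\eta_0,\phi\rangle|^2\big)^{1/2}\le e^{Ca-\Delta F}\sqrt{\mu_*}.
\]
For the other two terms we use \eqref{response} and \eqref{weightedW}. On the support of $T$, the weight $e^{\alpha(y-y_0)}$ costs a factor $e^{Ca}$ at most. Taking $\kappa=0$, we get
\[
|\langle\eta_1,\phi\rangle|\le\lambda\tau e^{Ca}e^{-B\rho a/10}\|\psi\|_{L^2(Q_*)}.
\]
Next take $\kappa=Bb/4\le\kappa_0/2$. Completing the square gives
\[
\|e^{-\kappa(x-m_1)}T\|\le e^{Ca}e^{\kappa^2/B-\kappa b}=\tau e^{Ca}e^{Bb^2/16},
\]
and $\Theta(\kappa)\le e^{Ca}e^{Bb^2/16}$. Since $e^{Bb^2/8}\le\lambda^{-1/2}$,
\[
\lambda|\langle T,V'\phi\rangle|\le\lambda^{3/2}\tau e^{Ca}\|\psi\|_{L^2(Q_*)}.
\]

We insert these bounds, \eqref{doubling} and \eqref{variance} in \eqref{pair}, and divide by $\sqrt{\mu_*}$. The result is
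\[
\lambda\tau e^{-C_3a}\le e^{Ca-\Delta F}+\lambda\tau e^{Ca}\big(e^{-B\rho a/10}+\lambda^{1/2}\big).
\]
Fix $\rho$ with $B\rho/10>C+C_3+1$. For small $\lambda$, the last term is at most half of the left side, and so
\begin{equation}\label{gain}
\Delta F\le\Lambda+Bb^2/4+C_4a .
\end{equation}
Fix $C_2=C_4+1$. If $b=a$, then $\Delta F\ge\kappa_+a=2\Lambda+C_2a$, while the right side of \eqref{gain} is $2\Lambda+C_4a$. If $b=a/5$, then $\Delta F=6\Lambda/5$, while the right side is $26\Lambda/25+C_4a$. For small $\lambda$, both cases are contradictory.

\step{Step 4: Coupling to the Right Edge}
Now take $T=\Phi e_1^+$. By Lemma \ref{lm-disp}, it satisfies \eqref{Thyp} with $\tau=e^{-B(L-m_1)^2/2}$. Step 3 and \eqref{scales} give $\tau\ge\lambda^{1/2}$. Let $n=m_2$. By \eqref{close}, $\Psi_n(V')e_1^+$ differs from $T$ by at most $C\lambda$ in $L^2(Q_*)$. This is negligible compared with $\tau e^{-Ca}$, so \eqref{variance} and \eqref{doubling} yield
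\[
\E|\langle\Psi_n(V')e_1^+,v_*\psi\rangle|^2\ge c_\lambda\mu_* .
\]
By \eqref{resample},
\begin{equation}\label{Kdiff}
K'-K=-i\lambda K'_{[n,w)}J\,\Psi_n(V')^*v_*\Psi_n(V)K_{[-w,n)}.
\end{equation}
The off-diagonal blocks of $K'_{[n,w)}$ have norm at most $Cw\eps$, and its diagonal blocks have singular values at least $1$. Since $\Psi_n(V)K_{[-w,n)}\beta=\psi$, we find
\[
|(K'\beta-K\beta)_+|\ge\lambda|\langle\Psi_n(V')e_1^+,v_*\psi\rangle|-Cw\eps\|\psi\|_{L^2(Q_*)}.
\]
As $w\eps\to0$, the first part of \eqref{low} follows from \eqref{doubling} and \eqref{where}. Finally, $Q_*$ is within distance $a$ of the right wall. By \eqref{tails}, $\|\Psi_n(V')e_j^-\|_{L^2(Q_*)}\le C_\lambda\eps$, and the second part of \eqref{low} follows from \eqref{Kdiff}.
\end{proof}

\section{Lyapunov Exponents and the Scaling Limit}\label{sec-avg}

In this section $\lambda$ is fixed. Unless we say otherwise, $O(\cdot)$ and $o(\cdot)$ refer to the limit $L\to\infty$ and may depend on $\lambda$. We use two more lengths,
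\[
g=2wL^2,\qquad\ell=\lceil e^{C_5L}\rceil,\qquad\mbox{where }C_5=2(C_1+C_2)+1 .
\]
Since $\kappa_0$ is large when $\lambda$ is small,
\begin{equation}\label{hier}
\ell^2\eps^2=o(e^{-\kappa_+L}),\qquad g^2\eps^2=o\big(\ell w^{-1}e^{-2\kappa_+L}\big).
\end{equation}
We show that a block of $\ell$ rows acts as a small isotropic scatterer.

\subsection{Size of the Backscattering in a Block}

Write $K_{[0,\ell)}=Ue^Y$ as in \eqref{polar}, and put $\sigma^2=\E\Tr Z^*Z$.

\begin{lemma}\label{lm-sigma}
We have $c_\lambda\ell w^{-1}e^{-2\kappa_+L}\le\sigma^2\le\nu\ell^2\eps^2$. In particular, $g\eps=o(\sigma)$.
\end{lemma}

\begin{proof}
The upper bound follows from $\|Y\|\le\ell\eps$. For the lower bound, let $A=K_{[0,\ell)}K_{[0,\ell)}^*$. Then $\|A-1\|\le3\|Y\|$, so $\sigma^2\ge c\Var A$. Variances of matrices are taken in the Hilbert--Schmidt norm.

Place $\lfloor\ell/4w\rfloor$ consecutive intervals $[t-2w,t+2w)$ in $[0,\ell)$. Let $A_t$ be the conditional expectation of $A$ given the rows with index $\ge t-2w$. The differences $A_t-A_{t+4w}$ are orthogonal, and $A_{t+4w}$ does not depend on the {\it central rows} $|m_2-t|\le w/2$. It therefore suffices to show that the variance of $A_t$ with respect to the central rows, all other rows being frozen, is at least $c_\lambda e^{-2\kappa_+L}$.

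By Lemma \ref{lm-cocycle}(2),
\[
A_t=G\,K\bar AK^*\,G^*+O(e^{-\alpha w/4}).
\]
Here $K$ is $K_{[t-w,t+w)}$ with the rows below $t-2w$ deleted, and $G$ is $K_{[t+w,\ell)}$ with the rows up to $t+w/2$ deleted. The matrix $\bar A$ is the conditional expectation of $K_{[0,t-w)}K_{[0,t-w)}^*$. Neither $G$ nor $\bar A$ depends on the central rows, and $\|G^{-1}\|\le2$. So it is enough to bound the variance of $K\bar AK^*$.

We have $\bar A=1+O(\ell\eps)$. The relation $KJK^*=J$ gives $K_{++}(K_{-+})^*=K_{+-}(K_{--})^*$. Hence
\[
(K\bar AK^*)_{+-}=2\,\Xi\,(K_{--})^*+O(\ell^2\eps^2),\qquad\Xi\equiv K_{+-}+\tfrac12K_{++}\bar A_{+-}=O(\ell\eps).
\]
Apply Proposition \ref{prop-low}, translated to row $t$, with $\beta_-=e_1^-$ and $\beta_+=\frac12\bar A_{+-}e_1^-$. Then $(K\beta)_+=\Xi e_1^-$. Resampling the site given by the proposition changes $K_{--}$ by $O(w\eps)$. Since the singular values of $K'_{--}$ are at least $1$, it changes $K\bar AK^*$ in norm by at least
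\[
2|(K'\beta-K\beta)_+|-O(\ell^2\eps^2).
\]
The required variance bound now follows from \eqref{low} and \eqref{hier}.
\end{proof}

\subsection{Mixing of the Channels on Each Edge}

Let $\pi_1$ be the real representation $Y\mapsto UYU^{-1}$ of $\mathcal K$ on the matrices $Y$ of \eqref{polar}, and let $\pi_2=\pi_1\otimes\pi_1$. Divide $[0,g)$ into $L^2$ intervals $[n-w,n+w)$. In each one, mark the two sites $(r,n)$ and $(L-r,n)$. Let $\mathcal F$ be the $\sigma$-algebra generated by all unmarked sites.

\begin{lemma}\label{lm-mix}
Let $U$ be the unitary factor of $K_{[0,g)}$. For $\pi=\pi_1$ and $\pi=\pi_2$,
\[
\E[\pi(U)\,|\,\mathcal F]=\Pi+O(g\eps),
\]
where $\Pi$ is the average of $\pi$ over Haar measure.
\end{lemma}

\begin{proof}
\step{Step 1: One Interval}
Freeze everything except the two marked sites of row $n$, and let $v_*$ be the sum of their potentials. Let $K^\circ$ denote matrices with these two sites deleted. By \eqref{resample} and \eqref{close},
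\[
K_{[n-w,n+w)}=K^\circ_{[n,n+w)}\big(1-i\lambda J\Phi^*v_*\Phi+O(\lambda^2)\big)K^\circ_{[n-w,n)}.
\]
Throughout this step, the constant in $O(\lambda^2)$ is independent of $\lambda$ and $L$. By Lemma \ref{lm-disp}, the matrix $-iJ\Phi^*v_*\Phi$ is within $o(1)$ of an element $X$ of the Lie algebra of $\mathcal K$. The two blocks of $X$ are independent, and each is formed from the half-plane modes and the marked site at that edge. For large $L$, the unitary factor of $K_{[n-w,n+w)}$ is thus
\begin{equation}\label{Un}
U_n=U'e^{\lambda X}U''+O(\lambda^2),
\end{equation}
with frozen $U',U''\in\mathcal K$.

The covariance of $X$ is nondegenerate. Indeed, a nonzero real linear functional of one block has the form $\int v_mh$, where $h$ is a nontrivial combination of the products in Lemma \ref{lm-disp}(4), reflected in the case of the right edge. If its variance were zero, (H1) with $\delta\to0$ would give $h=0$ on $m+Q$, which is impossible. The row $n$ enters only through conjugation by a diagonal unitary. By compactness, the covariance is at least $c>0$ uniformly in $n$ and $E$.

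Since $\mathcal K$ is connected, it follows that $\Var(d\pi(X)f)\ge c$ for every unit vector $f$ with $\Pi f=0$. By \eqref{Un},
\[
1-\|\E\,\pi(U_n)f\|^2=\Var(\pi(U_n)f)\ge c\lambda^2-C\lambda^4 .
\]
For small $\lambda$, we conclude that $\|\E\,\pi(U_n)-\Pi\|\le1-c\lambda^2$.

\step{Step 2: The Product}
By Lemma \ref{lm-cocycle}(1), $U$ equals the ordered product of the $U_n$ up to $O(g\eps)$. In each $U_n$, delete the marked sites of the earlier intervals. By Lemma \ref{lm-cocycle}(2), the total error is $O(e^{-\alpha w/4})$. The factors are now independent given $\mathcal F$. Step 1 shows that the conditional expectation of their product in the representation $\pi$ is within $(1-c\lambda^2)^{L^2}=o(\eps)$ of $\Pi$.
\end{proof}

\subsection{The Effect of One Block}

For a function $f$ on $U(\nu,\nu)$, put $\partial_Xf(G)=\frac d{dt}f(e^{tX}G)|_{t=0}$. Define
\[
\mathcal Lf=\E_{\rm Gauss}\,\partial_Y^2f,
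\]
where the block $Z$ of $Y$ has independent complex Gaussian entries with $\E|Z_{ij}|^2=1$. Write $G_n=K_{[0,n)}$ and $\vartheta=\sigma^2/(2\nu^2)$.

\begin{lemma}\label{lm-block}
Suppose that $f(UG)=f(G)$ for all $U\in\mathcal K$, and that the derivatives of $f$ of orders $1$, $2$ and $3$ along the fields $\partial_X$ are bounded. Then, for $n\ge g$,
\[
\E f(G_{n+\ell})-\E f(G_n)=\vartheta\,\E\,\mathcal Lf(G_n)+o(\vartheta).
\]
The error is uniform in $n$ and depends on $f$ only through these bounds.
\end{lemma}

\begin{proof}
Write $K_{[n,n+\ell)}=U_1e^Y$, $K_{[n-g,n)}=Ue^{Y'}$ and $\tilde Y=U^{-1}YU$. By the invariance of $f$ and Taylor's formula,
\begin{align*}
f(G_{n+\ell})-f(G_n)&=f(e^{\tilde Y}e^{Y'}G_{n-g})-f(e^{Y'}G_{n-g})\\
&=\big(\partial_{\tilde Y}f+\tfrac12\partial_{\tilde Y}^2f\big)(G_{n-g})+O\big(\|Y\|\|Y'\|+\|Y\|^3\big).
\end{align*}
The error has mean $O(g\eps\sigma+\ell\eps\sigma^2)$, which is $o(\sigma^2)$ by Lemma \ref{lm-sigma}.

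Apply Lemma \ref{lm-mix} to the interval $[n-g,n)$. The matrix $G_{n-g}$ does not depend on the marked sites, and $Y$ depends on them only up to $O(e^{-\alpha w/4})$. We may therefore replace $U$ by an independent Haar distributed element of $\mathcal K$, with an error $O(g\eps\sigma)=o(\sigma^2)$. For Haar distributed $U$, the block $\tilde Z$ of $\tilde Y$ satisfies, given $Z$,
\[
\E\tilde Z_{ij}=0,\qquad\E\tilde Z_{ij}\tilde Z_{kl}=0,\qquad\E\tilde Z_{ij}\overline{\tilde Z_{kl}}=\nu^{-2}\delta_{ik}\delta_{jl}\Tr Z^*Z .
\]
The expectation is thus $(2\nu^2)^{-1}\E[\Tr(Z^*Z)\,\mathcal Lf(G_{n-g})]+o(\sigma^2)$.

Deleting the rows below $n-g$ changes $Z$ by $O(e^{-\alpha g/4})$ and makes it independent of $G_{n-g}$. So the expectation factorizes up to $o(\sigma^2)$, and $\E\Tr Z^*Z=\sigma^2$ by stationarity. Finally, $\mathcal Lf$ is also invariant under $\mathcal K$, so $\mathcal Lf(G_{n-g})=\mathcal Lf(G_n)+O(g\eps)$.
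\end{proof}

\subsection{The Localization Length and the DMPK Diffusion}

\begin{proof}[Proof of Theorem \ref{thm-length}]
Let $1\le j\le\nu$. Call a subspace of $\C^{2\nu}$ {\it isotropic} if the form $J$ vanishes on it. This property is preserved by $U(\nu,\nu)$. Let $\zeta$ be the wedge product of an orthonormal basis of a $j$-dimensional isotropic subspace, and put
\[
f(G)=\log\|(\wedge^jG)\zeta\| .
\]
This function satisfies the hypotheses of Lemma \ref{lm-block}, uniformly in $\zeta$. If $P$ is the orthogonal projection on the image of the subspace under $G$, then
\[
f(e^YG)-f(G)=\Tr PY+\Tr PY^2-\Tr PYPY+O(\|Y\|^3).
\]
For Gaussian $Y$ we have $\E Y^2=\nu$ and $\E\Tr PYPY=2\Tr P_{++}\Tr P_{--}$. Isotropy gives $\Tr P_{++}=\Tr P_{--}=j/2$. Hence $\mathcal Lf$ is the constant $j(2\nu-j)$, and summing Lemma \ref{lm-block} over blocks shows that
\begin{equation}\label{growth}
N^{-1}\E f(G_N)=\frac\vartheta\ell\big(j(2\nu-j)+o(1)\big)
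\end{equation}
for all sufficiently large $N$, uniformly in $\zeta$.

Every $G\in U(\nu,\nu)$ can be written as $U_1e^YU_2$ with $U_1,U_2\in\mathcal K$ and $Z$ diagonal, nonnegative and decreasing. The top $j$ eigenvectors of $Y$ may be taken to be $(e_i^-+e_i^+)/\sqrt2$, $i\le j$. They span an isotropic subspace, with wedge product $\zeta_0$. For $U\in\mathcal K$ and $\zeta=(\wedge^jU)\zeta_0$, we get
\[
\log\|\wedge^jG\|\ \ge\ f(G)\ \ge\ \log\|\wedge^jG\|+\log|\langle\zeta_0,\wedge^j(U_2U)\zeta_0\rangle| .
\]
The last term is the logarithm of the modulus of a nonzero real analytic function on $\mathcal K$. Its Haar average is therefore finite, and it does not depend on $U_2$. Averaging \eqref{growth} over $U$ and letting $N\to\infty$ gives
\[
\gamma_\nu+\dots+\gamma_{\nu-j+1}=\frac\vartheta\ell\big(j(2\nu-j)+o(1)\big).
\]
Taking differences, we obtain
\begin{equation}\label{gammas}
\gamma_j=\frac\vartheta\ell\,\big(2j-1+o(1)\big),\qquad j=1,\dots,\nu .
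\end{equation}
By Lemma \ref{lm-sigma}, $c_\lambda w^{-1}e^{-2\kappa_+L}\le\gamma_1\le C_\lambda e^{(C_5-2\kappa_-)L}$. This proves \eqref{xi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dmpk}]
Let $\mathsf B_t$ be the diffusion on $U(\nu,\nu)$ with generator $\mathcal L$ and $\mathsf B_0=1$. It solves a linear stochastic differential equation, so $\mathsf B_t$ and $\mathsf B_t^{-1}$ have finite moments of all orders. Its law is invariant under conjugation by $\mathcal K$. On the symmetric space $\mathcal K\backslash U(\nu,\nu)$, the operator $\mathcal L$ is half the Laplacian for the metric $\Tr Z^*Z$. The positive roots are $t_i\pm t_j$, with multiplicity $2$, and $2t_j$, with multiplicity $1$. The radial part of $\mathcal L$ is therefore \eqref{dmpk} \cite[Chapter II, Section 3]{He}.

Let $f$ be smooth, compactly supported and invariant under $\mathcal K$ on both sides. Put $f_t(G)=\E f(\mathsf B_tG)$, so that $\partial_tf_t=\mathcal Lf_t$. Then $f_t(UG)=f_t(G)$. Since
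\[
\partial_Xf_t(G)=\E\,(\partial_{\mathsf B_tX\mathsf B_t^{-1}}f)(\mathsf B_tG),
\]
the derivatives of $f_t$ of each order are bounded, locally uniformly in $t$.

Let $n_i=g+i\ell$, and let $M$ be the largest $i$ with $n_i\le N$. If there is none, then $N<g$, $s=0$, and the claim follows from Lemma \ref{lm-cocycle}(1). Otherwise \eqref{gammas} gives $M\vartheta\to s$. By Lemma \ref{lm-block},
\[
\E f_{(M-i-1)\vartheta}(G_{n_{i+1}})-\E f_{(M-i)\vartheta}(G_{n_i})=o(\vartheta),\qquad0\le i<M .
\]
Summing over $i$ gives $\E f(G_{n_M})=\E f_{M\vartheta}(G_g)+o(1)$. The matrices $G_g$ and $K_{[n_M,N)}$ are within $O(\ell\eps)=o(1)$ of $\mathcal K$. Hence $\E f(G_N)\to f_s(1)=\E f(\mathsf B_s)$, which is the assertion.
\end{proof}

\section{Spectral Properties of the Disordered Strip}\label{sec-spec}

We now prove Theorem \ref{thm-pp}, by the spectral averaging argument of Kotani \cite{Ko}. Fix $\lambda$ and $L$ as in Theorem \ref{thm-length}, so that $0<\gamma_1(E)\le\gamma_\nu(E)\le\eps<\alpha$ for all $E\in I$.

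\step{Step 1: Regular Energies}
Call $E\in I$ {\it regular} for a configuration if, for both products $K_{[0,N)}$ and $K_{[-N,0)}^{-1}$, the logarithms of the singular values divided by $N$ converge to the numbers $\pm\gamma_j(E)$. Each $E$ is almost surely regular. By Fubini's theorem, the set $\Delta\subset I$ of irregular energies almost surely has Lebesgue measure zero.

Let $E$ be regular, and let $\psi=\Psi_n\beta_n$ be a nonzero solution with $\langle y\rangle^{-1}\psi\in L^2(\Omega)$. By the deterministic form of the multiplicative ergodic theorem \cite[Proposition 1.3]{Ru}, the limits of $|n|^{-1}\log|\beta_n|$ as $n\to\pm\infty$ exist and are among the $\pm\gamma_j(E)$. By \eqref{close}, $|\beta_n|$ grows at most polynomially, so both limits lie in $[-\gamma_\nu,-\gamma_1]$. Using \eqref{close} again, and $\gamma_\nu<\alpha$, we obtain the two bounds in statement (2) of the theorem. In particular $\psi\in L^2(\Omega)$, so $E$ is an eigenvalue.

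\step{Step 2: Spectral Averaging}
We use two standard results. The first is the eigenfunction expansion \cite{PSW}. The measure $\varrho=\Tr\big(\langle y\rangle^{-1}E_H(\cdot)\langle y\rangle^{-1}\big)$ is finite on $I$ and has the same null sets as $E_H$. Moreover $dE_H=P(E)\,d\varrho(E)$, where for $\varrho$-almost every $E$ the operator $P(E)$ is nonnegative and nonzero, and its range consists of solutions in $\langle y\rangle L^2(\Omega)$. The second result is spectral averaging \cite{CH}. If $H^0$ is selfadjoint, $u\ge0$ is bounded and $\Delta$ is a Lebesgue null set, then $u^{1/2}E_{H^0+tu}(\Delta)u^{1/2}=0$ for almost every $t$.

Consider the site $m=(r,-1)$. By Lemma \ref{lm-cocycle}(3), changing $v_m$ does not affect the exponents of $K_{[0,N)}$. It changes only one factor of $K_{[-N,0)}$. Hence $\Delta$ does not depend on $v_m$. Write $v_m=qu+\tilde v$ as in (H2), and freeze everything except $q$. Spectral averaging gives $u^{1/2}E_H(\Delta)u^{1/2}=0$ almost surely.

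It follows that, for $\varrho$-almost every $E\in\Delta$, the solutions in the range of $P(E)$ vanish on an open disc. By unique continuation \cite[Section 17.2]{Ho} they vanish identically. Since $P(E)\ne0$, we conclude that $\varrho(\Delta)=0$.

Thus $\varrho$-almost every $E\in I$ is regular, and it is an eigenvalue by Step 1. There are only countably many eigenvalues, so the spectrum in $I$ is pure point. Every eigenvalue is an atom of $\varrho$ and is therefore regular. This proves (1) and (2).

\step{Step 3: The Current}
The operator $V_yE_H(I)$ is bounded, so it suffices to prove (3) for a finite sum $\psi=\sum\psi_E$ of eigenfunctions with distinct eigenvalues. The time average then converges to $\sum\langle\psi_E,V_y\psi_E\rangle$. Each term vanishes, because $2V_y=i[H,y]$ and $\psi_E$ decays exponentially. \qed

\section{Appendix 1: Dispersion Curves and Edge Modes}\label{sec-app1}

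Let $\omega_j^\infty(k)$ be the eigenvalues of $p_x^2+(k-Bx)^2$ on $(0,\infty)$ with a Dirichlet condition at $0$. They are simple and analytic in $k$. They decrease from $+\infty$ to $(2j-1)B$ as $k$ runs over $\R$, and their derivative is $-B^{-1}$ times the square of the derivative at $0$ of the normalized eigenfunction, which is nonzero \cite{DBP}. For $E\in I$, there are thus unique numbers $k_1<\dots<k_\nu$ with $\omega_j^\infty(k_j)=E$. Let $\varphi_j^\infty$ be the corresponding real normalized eigenfunctions.

\begin{lemma}\label{lm-disp}
The following statements hold for large $L$, uniformly in $E\in I$.
\begin{enumerate}
\item There is $\delta>0$, independent of $L$ and $k\in\R$, such that $h_0(k)$ has at most one eigenvalue in $[E-\delta,E+\delta]$. Such an eigenvalue satisfies $|\omega_j'(k)|\ge\delta$.
\item The roots of $\omega_j(k)=E$ are $k_j^-$ and $k_j^+=BL-k_j^-$, for $j\le\nu$. With suitable signs, $\varphi_j(x;k_j^+)=\varphi_j(L-x;k_j^-)$. As $L\to\infty$, we have $k_j^-\to k_j$ and $\omega_j'(k_j^-)\to(\omega_j^\infty)'(k_j)<0$. Also $\varphi_j(\cdot\,;k_j^-)\to\varphi_j^\infty$ in $L^2$, and in $C^1$ on bounded intervals.
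\item For $x>0$,
\[
|\varphi_1^\infty(x)|\ge c\min(1,x)e^{-Bx^2/2-Cx},\qquad|\varphi_1^\infty(x)|+|(\varphi_1^\infty)'(x)|\le Ce^{-Bx^2/2+Cx}.
\]
\item On every nonempty open subset of the half-plane, the $\nu^2$ functions $\varphi_j^\infty\varphi_l^\infty e^{i(k_l-k_j)y}$ are linearly independent. So are the $\nu$ functions $\varphi_j^\infty e^{ik_jy}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reflection $x\mapsto L-x$ maps $h_0(k)$ to $h_0(BL-k)$, so we may assume $k\le BL/2$. By Agmon's estimate (see \eqref{agmon} below), eigenfunctions with bounded energy have norm $O(e^{-cL^2})$ on $x\ge3L/4$, both on the interval and on the half-line. A cutoff and the min-max principle show that $\omega_j(k)-\omega_j^\infty(k)\to0$, uniformly for $k\le BL/2$ and below any fixed energy.

The pairs $(j,k)$ for which $\omega_j^\infty(k)$ is close to $I$ form a compact set, with $j\le\nu$. On this set the eigenvalues are uniformly separated, so the eigenfunctions converge in $L^2$. They converge in $C^1$ on bounded intervals by the differential equation. The derivatives $\omega_j'$ converge by the Feynman--Hellmann formula. This proves (1) and (2).

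The function $\varphi_j^\infty$ is a parabolic cylinder function. By \cite[Section 12.9]{DLMF},
\begin{equation}\label{weber}
\varphi_j^\infty(x)\sim c_j\,x^{(E-B)/2B}e^{-Bx^2/2+k_jx},\qquad x\to\infty,
\end{equation}
with $c_j\ne0$, and its logarithmic derivative is $O(x)$. The ground state $\varphi_1^\infty$ has a simple zero at $0$ and no other zero, so (3) follows. The functions in (4) are real analytic, so a linear relation would hold on the whole half-plane. Terms with different frequencies in $y$ separate. Distinct pairs $(j,l)$ with the same difference $k_l-k_j$ have different sums $k_l+k_j$, and these are separated by \eqref{weber}.
\end{proof}

\section{Appendix 2: Technical Estimates and Examples}\label{sec-app2}

\subsection{The Fiber Resolvent at Complex Wave Numbers}

\begin{lemma}\label{lm-fiber}
There are $\alpha,C_0>0$ such that the following holds for large $L$, all $E\in I$ and all real $k$. For $0<|t|\le\alpha$, the operator $h_0(k+it)-E$ is invertible. For $\alpha/2\le|t|\le\alpha$ and all real $\kappa$,
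\[
\|e^{\kappa x}(h_0(k+it)-E)^{-1}e^{-\kappa x}\|\le C_0e^{\kappa^2/B+C_0|\kappa|}.
\]
Moreover, for each $\kappa\ge0$,
\begin{equation}\label{modetail}
\|e^{\kappa x}\varphi_j(\cdot\,;k_j^-)\|=\|e^{\kappa(L-x)}\varphi_j(\cdot\,;k_j^+)\|\le C(\kappa),
\end{equation}
where $C(\kappa)$ does not depend on $L$.
\end{lemma}

\begin{proof}
Let $X=k-Bx$, so that $h_0(k+it)=h_0(k)+2itX-t^2$ and $X^2\le h_0(k)$. If $h_0(k)$ has no eigenvalue in $[E-\delta,E+\delta]$, a Neumann series gives a bounded inverse for small $|t|$. Otherwise, by Lemma \ref{lm-disp}, there is exactly one such eigenvalue $\omega_j(k)$. The Neumann series then applies on the orthogonal complement of $\varphi_j$. By the Feynman--Hellmann formula, the Schur complement is
\[
\omega_j(k)-E+it\,\omega_j'(k)+O(t^2).
\]
Its modulus is at least $\delta|t|/2$ if $|t|\le\alpha$ and $\alpha$ is small. In both cases $G=(h_0(k+it)-E)^{-1}$ exists and $\|G\|\le C/|t|$.

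Let $R^2=\max I+\alpha^2+1$, and let $\chi$ be the indicator function of $\{|X|\le R\}$. Consider real Lipschitz functions $f$ on $\R$ that vanish on this set and satisfy $|f'|\le(|X|-R)_+$. For such $f$ we have $X^2-f'^2-t^2-E\ge1-R^2\chi$. Let $(h_0(k+it)-E)\psi=\eta$. The real part of the pairing with $e^{2f}\psi$ gives Agmon's inequality
\begin{equation}\label{agmon}
\|e^f\psi\|\le\|e^f\eta\|+R\|\chi\psi\| .
\end{equation}
For $\alpha/2\le|t|\le\alpha$ it implies $\|e^fG\chi\|\le C$. Replacing $(f,t)$ by $(-f,-t)$ and taking adjoints, we get $\|\chi Ge^{-f}\|\le C$. A second use of \eqref{agmon} yields $\|e^fGe^{-f}\|\le C$.

Now choose $f'=\operatorname{sgn}(\kappa)\min\big(|\kappa|,(|X|-R)_+\big)$. The oscillation of $\kappa x-f$ over $\R$ is
\[
\int_\R(|\kappa|-|f'|)\,dx=\frac{\kappa^2+2R|\kappa|}B ,
\]
and the resolvent bound follows. Taking $t=0$ and $\eta=0$ in \eqref{agmon} gives \eqref{modetail}, since $k_j^-$ is bounded.
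\end{proof}

\subsection{Examples of Random Potentials}\label{sub-ex}

In both examples, we choose $r$ large enough and multiply $v$ by a constant so that \eqref{vbound} holds. Hypothesis (H2) is then immediate.

\step{Impurities of Random Position, Size and Strength}
Let $u\ge0$ be continuous, compactly supported and not identically zero. Put
\[
v(z)=q\,u\big((z-\zeta)/\rho\big),
\]
where $q$ is bounded and has a density, $\zeta$ is uniform on $Q$, $\rho$ is uniform on $(0,1)$, and the three are independent. Define the local average
\[
h_\rho(\zeta)=\Big(\rho^2\!\int u\Big)^{-1}\int u\big((z-\zeta)/\rho\big)h(z)\,dz .
\]
Then $\|h-h_\rho\|_{L^2(Q)}\le C\rho\|\nabla h\|_{L^2(Q_r)}$. Conditioning on $(\zeta,\rho)$ gives
\[
\Var\!\int vh\ge c\int_0^1\rho^4\|h_\rho\|^2_{L^2(Q)}\,d\rho .
\]
Restricting the integral to $c'\delta/2<\rho<c'\delta$, with $c'$ small, proves (H1) with $p=5$.

\step{The Anderson Potential with Higher Harmonics}
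Let $q_n$, for $n\in\Z_{\ge0}^2$, be independent, identically distributed, bounded random variables with a density. For any $\eta>0$, put
\[
v=1_Q\Big(q_0+\eta\sum_{n\ne0}|n|^{-3}q_n\cos(\pi n_1x)\cos(\pi n_2y)\Big).
\]
Expand $h$ in the cosine basis of $L^2(Q)$. The terms with $|n|>1/\delta$ contribute at most $\delta^2\|\nabla h\|^2_{L^2(Q)}$ to $\|h\|^2_{L^2(Q)}$. The remaining terms contribute at most $C\delta^{-6}\Var\int vh$. This is (H1) with $p=6$.

\end{document}
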